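\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\cha}{\widehat{CH}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\chh}{\widehat{ch}}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Tdh}{\widehat{Td}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\am}{a}
\DeclareMathOperator{\dv}{div}
\newcommand{\dd}{\mathrm{d}_{\mathcal D}}
\newcommand{\Dt}{\widetilde{\mathcal D}}
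\newcommand{\sm}{\mathrm{sm}}
\newcommand{\ov}{\overline}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}

\begin{document}
\title[Arithmetic Grothendieck-Riemann-Roch for stacks]{The arithmetic Grothendieck-Riemann-Roch theorem for proper morphisms of algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burgos Gil, Freixas i Montplet and Li\c tcanu proved an arithmetic Grothendieck-Riemann-Roch theorem for projective morphisms of regular arithmetic varieties. We extend it, in all degrees and at all primes, to arbitrary proper morphisms of regular separated stacks over $\ZZ$ with finite stabilizers and the resolution property. The morphism need not be representable, generically smooth or tame. For a tame morphism the formula holds for all perfect complexes. In general it holds for those of finite relative cohomological dimension, and we show that it cannot be extended to the whole arithmetic $K$-group. For this purpose we construct and classify the theories of generalized analytic torsion for orbifolds.
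\end{abstract}
\maketitle

\section{Introduction}

The Grothendieck-Riemann-Roch theorem computes the Chern character of a direct image. In its arithmetic counterpart, vector bundles carry hermitian metrics and direct images are corrected by analytic torsion. For projective morphisms that are smooth over $\CC$, this counterpart is due to Gillet and Soul\'e in degree one \cite{GS92} and to Gillet, R\"ossler and Soul\'e in all degrees \cite{GRS}. Burgos Gil, Freixas i Montplet and Li\c tcanu removed the smoothness assumption \cite{BFL3}. Their theorem applies to regular quasi-projective schemes, and to each of the theories of generalized analytic torsion that they classified in \cite{BFL2}. However, many of the spaces of arithmetic intersection theory are stacks, beginning with the moduli of curves and of abelian varieties. By the work of Kawasaki \cite{Ka} and To\"en \cite{To}, the Riemann-Roch formula of a stack over a field takes place on its inertia stack.

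In this article we prove the arithmetic theorem for an arbitrary proper morphism $f\colon\cX\to\cY$ of regular separated stacks over $\ZZ$ with finite stabilizers and the resolution property. It reads
\[
\chh(\ov f_*\alpha)=If_*\bigl(\chh(\alpha)\Tdh(\ov f)\bigr)-\am\bigl(If_*(\ch(\alpha)\Td(T_f)S(T_f))\bigr),
\]
where $If$ is the induced morphism of cyclotomic inertia stacks and $S$ is the genus of the chosen theory of analytic torsion (Theorem \ref{thm:main}). There are two main difficulties.

The first is archimedean. A morphism of orbifolds does not in general factor into a closed immersion and a projective bundle, so the construction of \cite{BFL2} is not available. We define analytic torsion first for morphisms whose source is a quotient by a finite diagonalizable group, and show that it extends uniquely to all proper morphisms. The resulting theories are classified by one power series for each root of unity.

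The second occurs at the primes where $f$ is wild. There $f_*$ can have infinite cohomological dimension and $If$ can fail to be proper, so neither side of the formula is defined a priori. The left side makes sense for the complexes $E$ such that $f_*(E\otimes-)$ has finite cohomological dimension, which we call admissible. If $f$ is tame, every perfect complex is admissible. We show that the Chern character of an admissible complex behaves as a class with proper support. This gives a meaning to the right side, and the formula then holds with no error term at the wild primes. Some restriction on $E$ is necessary: for a proper Deligne-Mumford stack over $\ZZ$ with a nontrivial stabilizer in characteristic zero, there is no direct image on the whole arithmetic $K$-group (Proposition \ref{prop:nogo}).

We work over $\ZZ$, which covers rings of $S$-integers but not every arithmetic ring allowed in \cite{BFL3}. Analytic torsion is treated axiomatically, as it is there. We do not compare it with the spectral torsion of orbifolds defined by Ma \cite{Ma1,Ma2}.

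The article is organized as follows. Section \ref{sec:chow} introduces the arithmetic Chow groups of inertia stacks and their direct images. Section \ref{sec:K} deals with arithmetic $K$-theory and characteristic classes. In section \ref{sec:torsion} we construct and classify the theories of analytic torsion, proving along the way the first cases of the Riemann-Roch formula. Section \ref{sec:ARR} contains the statement and proof of the main theorem, followed by the counterexample and two computations.

\section{Arithmetic Chow groups of stacks}\label{sec:chow}

\subsection{Stacks, inertia and charts}
The base ring $k$ is $\ZZ$ or $\RR$, and a subscript $\RR$ denotes base change to $\RR$. A \emph{variety} is a regular quasi-projective $k$-scheme. It need not be connected, and over $\ZZ$ a component may be \emph{vertical}, that is, lie over a prime. An \emph{arithmetic stack} is a regular separated algebraic stack of finite type over $k$, with finite stabilizers, on which every coherent sheaf is a quotient of a vector bundle. By \cite[Thm.~1.1]{Tot}, these are the regular separated stacks $[X/\GL_r]$ with $X$ quasi-affine of finite type. They have finite diagonal. An \emph{orbifold} is an arithmetic stack over $\RR$. Functors on complexes are always derived.

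A stack is \emph{tame} if its geometric stabilizers are linearly reductive. It then has finite cohomological dimension \cite[Thm.~3.2]{AOV}. A morphism $f$ is tame if the kernels of the maps $\Aut(x)\to\Aut(f(x))$ are linearly reductive. Representable morphisms and morphisms of orbifolds are tame.

An \emph{alteration} of a separated integral scheme or stack is a proper, surjective, generically finite morphism $q$ from a connected variety. Its degree is the generic rank of $q_*\OO$. For stacks of finite type with finite diagonal, alterations exist by \cite[Thm.~2.7]{EHKV}, Chow's lemma and \cite[Thms.~4.1 and 8.2]{dJ}. An alteration of a disconnected arithmetic stack consists of one alteration for each component.

Let $\mu=\Spec k[\QQ/\ZZ]=\varprojlim\mu_n$, with characters $\chi^\theta$, $\theta\in\QQ/\ZZ$. A \emph{$\mu$-variety} is a variety $X$ on which $\mu$ acts through some $\mu_n$. The fixed scheme $X^\mu$ is regular, and its normal bundle has no part of weight zero \cite[Prop.~3.1]{Th2}. By linear reductivity, a smooth equivariant morphism induces a smooth morphism of fixed schemes.

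The \emph{cyclotomic inertia} $I\cX$ parametrizes the pairs $(x,\sigma)$, where $x$ is an object of $\cX$ and $\sigma\colon\mu\to\Aut(x)$ is a homomorphism. If $\cX=[X/\GL_r]$, then
\[
I\cX=\coprod_\sigma[X^\sigma/L_\sigma],
\]
where $\sigma$ runs over the conjugacy classes of homomorphisms $\mu\to\GL_r$ and $L_\sigma$ is the centralizer. Only finitely many terms are nonempty. Hence $I\cX$ is an arithmetic stack, affine over $\cX$. On each component, $\sigma$ factors through a closed immersion of a fixed $\mu_n$. The functor $I$ commutes with fiber products, and over $\CC$ it gives the usual inertia stack. The use of $\mu_n$ in place of cyclic groups goes back to \cite{Th2,VV}.

\begin{definition}
A \emph{chart} of $\cX$ is a $\mu$-variety $W$ with a morphism $[W/\mu_n]\to\cX$ such that $W\to\cX$ is smooth. The integer $n$ may be replaced by any multiple.
\end{definition}

For a chart, the morphisms $[W/\mu_n]\to\cX$ and $W^\mu\to I\cX$ are smooth. If $W$ and $W'$ are charts, so is $W\times_\cX W'$, and its fixed scheme is $W^\mu\times_{I\cX}W'^\mu$. Given $f\colon\cX\to\cY$ and a chart $W$ of $\cY$, we write $f_W\colon\cX_W\to[W/\mu_n]$ for the base change. It is a morphism of arithmetic stacks, and $\cX_W$ is tame if $f$ is. The next lemma is a variant of the approximations used in \cite{EG}.

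\begin{lemma}\label{lem:lift}
Every morphism from a variety $Z$ to $I\cX$ factors through $W^\mu$ for some chart $W$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the tautological bundle of $[X/\GL_r]$. Its pull-back to $Z$ is graded by $\QQ/\ZZ$. Choose an embedding $Z\to\PP^a$, a graded free $k$-module $V$ and a graded surjection $V\otimes\OO(-1)\to\mathcal E|_Z$. Let $W$ be the stack over $\cX\times\PP^a$ of surjections $V\otimes\OO(-1)\to\mathcal E$, with $\mu$ acting through $V$. It is open in a vector bundle, hence smooth over $\cX$. It is quasi-affine over a Grassmann bundle on $\PP^a$, hence a variety. The chosen surjection gives the map $Z\to W^\mu$.
\end{proof}

\begin{lemma}\label{lem:finite}
If $\cX$ is tame, then $I\cX\to\cX$ is finite. If $f$ is proper and tame, then $If$ is proper.
\end{lemma}
\begin{proof}
For the first claim it suffices to check the valuative criterion. Let $x$ be a point with values in a discrete valuation ring, and let $\mu_n$ be embedded in the generic fiber of $\Aut(x)$. Its closure $H$ is a finite flat commutative group scheme with linearly reductive special fiber. Thus its Cartier dual is \'etale, and $H=\mu_n$. The second claim follows by applying the first to $\cX_W$, since the schemes $W^\mu$ cover $I\cY$.
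\end{proof}

\subsection{Arithmetic Chow groups}
Put $e(\theta)=\exp(2\pi i\theta)$, and let $\Lambda$ be the field generated by these roots of unity. All Chow groups and groups of currents are tacitly tensored with $\Lambda$ over $\ZZ$.

For an arithmetic stack $\cJ$ we put $\Dt(\cJ)=\bigoplus_p\Dt^{2p-1}_{\mathrm{cur},\mathrm a}(\cJ_\RR,p)$, in the notation of \cite[\S2]{BFL3}. Its elements are the real currents of types $(p-1,p-1)$ on the orbifold $\cJ(\CC)$ with the usual invariance under conjugation, modulo the images of $\partial$ and $\ov\partial$. The Dolbeault lemma has the same consequences as on a manifold. The smooth classes inject into $\Dt(\cJ)$, they are the classes $\eta$ with $\dd\eta$ smooth, and every closed current of type $(p,p)$ is smooth modulo the image of $\dd$.

For a variety $Z$, let $\cha(Z)$ be the sum of the arithmetic Chow groups with coefficients in arbitrary currents \cite[\S2]{BFL3}. It is covariant for proper morphisms and contravariant for smooth ones. The maps $\am$ and $\omega$ are normalized by $\omega\circ\am=\dd$, and the cokernel of $\am$ is $\CH(Z)$. The classes with smooth curvature $\omega$ form the ring $\cha(Z)_\sm$ of \cite{GS90}. This ring is contravariant for all morphisms and acts on $\cha(Z)$, with a projection formula. For vertical $Z$ both groups equal $\CH(Z)$.

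\begin{definition}
An element of $\cha(\cJ)_\sm$ assigns a class in $\cha(Z)_\sm$ to each morphism from a variety $Z$ to $\cJ$, compatibly with pull-back. The group $\cha(\cJ)$ is the quotient of $\cha(\cJ)_\sm\oplus\Dt(\cJ)$ that identifies a smooth class $\eta$ with $\am(\eta)$. We write its elements $c+\am(\eta)$.
\end{definition}

For a variety this gives back the previous groups. An operational approach to arithmetic intersection theory on Deligne-Mumford stacks was introduced by Gillet \cite{Gi}.

\begin{lemma}\label{lem:descent}
An element of $\cha(I\cX)$ is the same as a family of classes in $\cha(W^\mu)$, indexed by the charts of $\cX$ and compatible with smooth morphisms of charts. If $k=\RR$, the same holds for $\Dt(I\cX)$.
\end{lemma}
\begin{proof}
Let a compatible family be given. Lemma \ref{lem:lift}, applied to an alteration $q\colon Z\to I\cX$, provides a chart with $W^\mu\to I\cX$ surjective. Currents descend along surjective submersions, so the curvatures of the family come from a closed current on $I\cX$. After subtracting an element of $\Dt(I\cX)$, we may assume that they are smooth. Now we can pull back the family to any variety over $I\cX$, by lifting to a chart. Two lifts give the same class, because together they define a lift to the fiber product. This produces the required element of $\cha(I\cX)_\sm$. An element that vanishes on all charts has zero curvature, so it lies in $\cha(I\cX)_\sm$, and it is zero by Lemma \ref{lem:lift}.

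For $\Dt$, the same argument gives a smooth class $\eta_Z$ on $Z$. By base change and the projection formula, $q_*\eta_Z/\deg q$ restricts to the given class on each chart. Uniqueness follows from $q_*q^*\eta=(\deg q)\eta$ for smooth $\eta$.
\end{proof}

\subsection{Direct images}
Let $q\colon Z\to I\cX$ be a proper morphism from a variety. Base change to the charts and Lemma \ref{lem:descent} define $q_*\colon\cha(Z)\to\cha(I\cX)$. This map is functorial in $Z$, commutes with $\am$ and satisfies the projection formula. For an alteration, $q_*1=\deg q$.

We call a class $\cQ$ of such morphisms \emph{large} if it is closed under finite disjoint unions and every integral scheme proper over $I\cX$ has an alteration in $\cQ$. A family of maps $(\phi_q)_{q\in\cQ}$ is \emph{compatible} if $\phi_{q'}=\phi_q\circ h_*$ whenever $q'\simeq q\circ h$. Below, $B$ is a $\Lambda$-vector space and all maps are $\Lambda$-linear. Recall that $\tau_Z=\ch\cdot\Td(T_{Z/k})$ is an isomorphism $K_0(Z)_\Lambda\to\CH(Z)$ that commutes with proper direct images \cite[\S18.3, \S20.1]{Fu}.

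\begin{lemma}\label{lem:kernel}
Let $\cQ$ be large and let $\phi_q\colon K_0(Z)_\Lambda\to B$ be a compatible family. If $q_*\tau_Z(y)$ vanishes in $\CH(W^\mu)$ for every chart $W$, then $\phi_q(y)=0$.
\end{lemma}
\begin{proof}
Choose an alteration $q_0\colon Z_0\to I\cX$ in $\cQ$ and lift it to a chart. By the Riemann-Roch theorem on that chart, $q_0^*q_*y=0$ in $K_0(Z_0)_\Lambda$. The class $v=q_{0*}\OO$ has nonzero rank everywhere. Hence $q^*v$ has an inverse $q^*w$, where $w$ is a polynomial in $v$ on each component of $I\cX$. Put $y'=y\cdot q^*w$. Then $q_0^*q_*y'=0$ as well.

Since $I\cX$ is regular, the derived tensor product of $y'$ and $\OO_{Z_0}$ over $I\cX$ is a class $z\in G_0(Z\times_{I\cX}Z_0)_\Lambda$. Its direct image on $Z$ is $y'\cdot q^*v=y$, and its direct image on $Z_0$ is $q_0^*q_*y'=0$. By d\'evissage, $z$ is a direct image from a member of $\cQ$. Compatibility gives $\phi_q(y)=\phi_{q_0}(0)=0$.
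\end{proof}

\begin{proposition}\label{prop:codescent}
Let $\cQ$ be large and let $\phi_q\colon\cha(Z)\to B$ be a compatible family. Assume that $\phi_q(\am(\eta))=\psi(q_*\eta)$ for a map $\psi\colon\Dt(I\cX)\to B$. Then there is a unique $\phi\colon\cha(I\cX)\to B$ with $\phi\circ q_*=\phi_q$ and $\phi\circ\am=\psi$.
\end{proposition}
\begin{proof}
With $q_0$ as above, we are forced to put
\[
\phi(c+\am(\eta))=\phi_{q_0}(q_0^*(c/\deg q_0))+\psi(\eta),
\]
and this is well defined. The maps $\phi'_q=\phi_q-\phi\circ q_*$ vanish on the image of $\am$. They therefore form a compatible family on the groups $\CH(Z)\simeq K_0(Z)_\Lambda$. Given $y\in\cha(Z)$, write $q_*y=c+\am(\eta)$ and put $y_0=q_0^*(c/\deg q_0)$. Then $\phi'_{q_0}(y_0)=0$, and the class $(y,-y_0)$ on $Z\amalg Z_0$ has direct image $\am(\eta)$. Lemma \ref{lem:kernel} gives $\phi'_q(y)=0$.
\end{proof}

Let $f\colon\cX\to\cY$ be proper and tame. Taking $\phi_q=(If\circ q)_*$, we obtain
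\[
If_*\colon\cha(I\cX)\longrightarrow\cha(I\cY).
\]
By uniqueness, it is functorial and satisfies the projection formula. It also commutes with smooth base change on $\cY$. Indeed, for a smooth class $c$, the value of $If_*c$ on a chart $W$ is obtained by pulling $c$ back to an alteration of $I\cX\times_{I\cY}W^\mu$, dividing by the degree and pushing forward. This does not depend on the alteration, since any two are dominated by a third.

\section{Arithmetic $K$-theory and characteristic classes}\label{sec:K}

A \emph{space} will be either an arithmetic stack or a $\mu$-variety. For a $\mu$-variety $X$ we put $IX=X^\mu$, and all sheaves, morphisms and metrics are understood to be equivariant. We write $K_i(X)_\Lambda$ for $K_i(X)\otimes\Lambda$ if $X$ is a stack. If $X$ is a $\mu$-variety, it denotes $K_i(X)\otimes_{\ZZ[\QQ/\ZZ]}\Lambda$, with $\chi^\theta$ mapped to $e(\theta)$.

A \emph{metric} on a perfect complex $E$ is a quasi-isomorphism of $E_\RR$ with a bounded complex of hermitian vector bundles, invariant under conjugation. The hermitian cones and Bott-Chern classes of \cite{BFL1} use only such resolutions, and are defined in the same way on orbifolds. On $IX$ there is an orthogonal decomposition $\ov E=\bigoplus_\theta\ov E_\theta$ into weights. Using the classes of \cite[\S4]{BFL3} on each variety over $IX$, we define in $\cha(IX)_\sm$
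\[
\chh(\ov E)=\sum_\theta e(\theta)\chh(\ov E_\theta),\qquad
\Tdh(\ov E)=\prod_\theta\Tdh_\theta(\ov E_\theta).
\]
On the right the action is forgotten, $\Td_0$ is the Todd class, and $\Td_\theta$, for $\theta\ne0$, is the multiplicative class of $(1-e(-\theta)e^{-x})^{-1}$. The curvatures are written $\ch(\ov E)$ and $\Td(\ov E)$.

The tangent complex $T_f$ of a morphism of spaces is perfect, because the spaces are regular. We write $\ov f$ for $f$ together with a metric on $T_f$, and $\Tdh(\ov f)$ for its Todd class. A composition receives the hermitian cone metric, so that $\Tdh(\ov g\,\ov f)=\Tdh(\ov f)\cdot If^*\Tdh(\ov g)$.

It is convenient to use the virtual objects and virtual metrics of Deligne \cite[\S\S4--5]{De}. Let $V(X)$ be the Picard groupoid of virtual vector bundles, that is, the fundamental groupoid of the $K$-theory space. It has $\pi_0=K_0(X)$ and $\pi_1=K_1(X)$. Perfect complexes define objects of $V(X)$, and exact functors act on it.

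For a vector bundle $E$, let $M(E)$ be the set of formal sums $\ov E+\eta$ with $\eta\in\Dt(IX)$, where the difference of two metrics is identified with their Bott-Chern class for $\ch$. It is a torsor under $\Dt(IX)$, whose elements we call \emph{virtual metrics}. The Bott-Chern class of a short exact sequence gives an isomorphism $M(E')+M(E'')\simeq M(E)$, and these isomorphisms are associative for filtrations. By the universal property of $V(X)$, the functor $M$ extends additively to $V(X)$. The torsor $M(E)$ depends only on the restriction of $E$ to $IX_\RR$, and a metric on a complex defines an element of it. The action of automorphisms is a homomorphism
\[
\reg\colon K_1(X)\longrightarrow\Dt(IX).
\]

For $m=\ov E+\eta$ and a metrized complex $\ov G$ we put
\begin{gather*}
\chh(E,m)=\chh(\ov E)+\am(\eta),\qquad \ch(m)=\ch(\ov E)+\dd\eta,\\
m\otimes\ov G=\ov E\otimes\ov G+\eta\ch(\ov G).
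\end{gather*}
These do not depend on the way $m$ is written.

\begin{definition}
The group $\widehat K_0(X)$ consists of the isomorphism classes of pairs $(E,m)$, with $E\in V(X)$ and $m\in M(E)$.
\end{definition}

The map $\chh$ is a homomorphism from $\widehat K_0(X)$ to $\cha(IX)$. Formulas in metrized complexes will be extended to $\Lambda$-linear combinations without further mention.

\section{Direct images and generalized analytic torsion}\label{sec:torsion}

\subsection{Transfers}
Let $\ov f\colon X\to Y$ be a proper morphism of spaces over $\RR$. For a current $\eta$, put $\ov f_\flat\eta=If_*(\eta\Td(\ov f))$.

\begin{definition}
A \emph{weak transfer} for $\ov f$ is a family of maps $t_f\colon M(E)\to M(f_*E)$, natural and additive in $E\in V(X)$, such that $t_f(m+\eta)=t_f(m)+\ov f_\flat\eta$. It is a \emph{transfer} if moreover
\begin{itemize}
\item[(D)] $\ch(t_fm)=\ov f_\flat\ch(m)$.
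\end{itemize}
\end{definition}

The analytic torsion class of a transfer is $T(\ov f,\ov E,\ov{f_*E})=\ov{f_*E}-t_f(\ov E)$. In terms of $T$, the definition consists of the anomaly formulas and the differential equation of \cite{BFL2}. If $f$ comes from a proper tame morphism over $k$, we put $\ov f_*(E,m)=(f_*E,t_fm)$. For varieties this is the direct image of \cite[\S5]{BFL3}.

A change of metric on $T_f$ adds to $\Tdh(\ov f)$ a Bott-Chern class $\am(\widetilde{\Td})$. We then replace $t_f(m)$ by $t_f(m)+If_*(\ch(m)\widetilde{\Td})$. This identifies the transfers for the two metrics, compatibly with composition. So we may speak of a transfer for $f$. When dealing with weak transfers, we fix metrics on the tangent bundles of the spaces and use the induced metrics on morphisms.

We shall consider three further properties.
\begin{itemize}
\item[(P)] $t_f(m\otimes f^*\ov G)=t_f(m)\otimes\ov G$.
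\item[(B)] If $f'$ is the base change of $f$ by a smooth morphism $\varphi$, then $\varphi^*t_f=t_{f'}\varphi^*$.
\item[(R)] If $f$ comes from a proper tame morphism over $k$, the class
\[
\delta_f(E)=\chh(f_*E,t_fm)-If_*\bigl(\chh(E,m)\Tdh(\ov f)\bigr)
\]
vanishes for every $E$ over $k$.
\end{itemize}
The class $\delta_f(E)$ is independent of all metrics and additive in $E$. If $t_{gf}=t_gt_f$, then
\begin{equation}\label{eq:cocycle}
\delta_{gf}(E)=\delta_g(f_*E)+Ig_*\bigl(\delta_f(E)\Tdh(\ov g)\bigr).
\end{equation}
A family of transfers is \emph{transitive} if $t_{gf}=t_gt_f$ always holds. A weak transfer between $\mu$-varieties is \emph{linear} if it satisfies (P) for the characters $\chi^\theta$.

\begin{definition}
A \emph{theory of generalized analytic torsion for orbifolds} is a transitive family of transfers, one for each proper morphism of orbifolds, that satisfies (P) and (B).
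\end{definition}

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item A weak transfer for $\ov f$ exists if and only if $\reg\circ f_*=\ov f_\flat\circ\reg$ on $K_1(X)$. The weak transfers then form a torsor under $\Hom(K_0(X),\Dt(IY))$.
\item Let $p\colon Z\to X$ be proper and tame, with $p_*$ surjective on $K_0(\,\cdot\,)_\Lambda$, and let $t_{fp}=t_ft_p$. For $\mu$-varieties, assume that these are linear. If $p$ and $fp$ satisfy one of {\rm(D), (P), (R)}, so does $f$. The same holds for {\rm(B)} in a transitive family.
\end{enumerate}
\end{lemma}
\begin{proof}
The maps $M(E)\to M(f_*E)$ with linear part $\ov f_\flat$ form a torsor under $\Dt(IY)$, additive in $E$. A weak transfer is an additive trivialization of these torsors. The group $K_1(X)$ acts on them by $\reg\circ f_*-\ov f_\flat\circ\reg$. If this vanishes, they form a commutative extension of $K_0(X)$ by $\Dt(IY)$, which splits because $\Dt(IY)$ is divisible. This proves (1).

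In (2), the difference between the two sides of each property is independent of $m$. It is thus a linear map on $K_0(X)_\Lambda$, and it satisfies the analogue of \eqref{eq:cocycle}. Hence it vanishes on the image of $p_*$.
\end{proof}

\subsection{Equivariant varieties}
We start from two known results. The homogeneous theory $T^h$ of \cite[\S7]{BFL2} is a transitive family of transfers for projective morphisms of smooth varieties, and it satisfies (P) and (B). The main theorem of \cite[Thm.~6.3]{BFL3} says that it satisfies (R) for varieties that are flat over $k$.

\begin{lemma}\label{lem:vertical}
Property {\rm(R)} holds for $T^h$ and all projective morphisms $f\colon X\to Y$ of varieties.
\end{lemma}
\begin{proof}
If $X$ and $Y$ are vertical, this is the classical Riemann-Roch theorem. Let $X$ be vertical and $Y$ flat. By \eqref{eq:cocycle} and passage to a flag bundle, it suffices to treat a line bundle $L$. Embed $X$ in $P=Y\times\PP^a\times\PP^b$ in such a way that $L$ extends to $P$. Let $j\colon A\to\widetilde P$ be the exceptional divisor of the blow-up along $X$. Property (R) is known for $A\to X$ and $\widetilde P\to Y$, so it remains to see that $\delta_j(j^*L)=0$. With the trivial metric, $\widehat c_1(\OO(A))=(A,0)$. Therefore
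\[
\chh(j_*j^*L)=\chh(\ov L)(1-e^{-(A,0)})=j_*\bigl(\ch(j^*L)\Td(T_j)\bigr).\qedhere
\]
\end{proof}

For $\mu$-varieties with trivial action, we define transfers by applying $T^h$ to each weight and summing with the coefficients $e(\theta)$. They are transitive and satisfy (P), (B) and (R).

Next let $j\colon A\to X$ be a closed immersion of $\mu$-varieties over $\RR$, with normal bundle $N$. The functor $j^*j_*$ is the integral transform with kernel $\OO_A\otimes^L_{\OO_X}\OO_A$ on $A\times A$. The cohomology sheaves of this kernel are the bundles $\bigwedge^aN^\vee$ on the diagonal. Its canonical filtration thus gives an isomorphism in $V(A)$
\begin{equation}\label{eq:koszul}
j^*j_*F\simeq F\otimes\lambda_{-1}N^\vee,\qquad \lambda_{-1}N^\vee=\sum_a(-1)^a{\textstyle\bigwedge^a}N^\vee .
\end{equation}
For a vector bundle $F$ it is given by the cohomology sheaves of $j^*j_*F$, and in this form it is also defined over $\ZZ$.

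Call $j$ \emph{special} if $A^\mu$ is a union of components of $X^\mu$. In this case we define $\kappa_j(m)\in M(j_*F)$ to be $m\otimes\lambda_{-1}\ov N{}^\vee$ on $A^\mu$, by means of \eqref{eq:koszul}. On the rest of $X^\mu$ the complex $j_*F$ is acyclic, and we take the zero element.

\begin{lemma}\label{lem:koszul}
The $\kappa_j$ form a transitive family of transfers that satisfies {\rm(P), (B)} and {\rm(R)}. Moreover, \eqref{eq:koszul} commutes with direct image by proper morphisms $X'\to X$ transverse to $j$.
\end{lemma}
\begin{proof}
Since $N$ has no weight zero on $A^\mu$, the formula for the classes of exterior powers \cite{GS90b} gives $\chh(\lambda_{-1}\ov N{}^\vee)=\Tdh(\ov N)^{-1}$. So $\kappa_j$ is a transfer and satisfies (R). Property (P) is clear. In a transverse square, with $A'=A\times_XX'$, the pull-back of the kernel of $j$ and the direct image of the kernel of $A'\to X'$ are the same complex on $A'\times A$. Both operations carry the cohomology sheaves to vector bundles on the graph of $A'\to A$, so they respect the canonical filtration. This proves (B) and the last claim.

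Let $j'\colon A''\to A$ be special, and let $F$ be a vector bundle on $A''$. The filtration of $j^*j_*$ induces one on $(jj')^*(jj')_*F$. A local computation with Koszul complexes shows that its spectral sequence degenerates. On the cohomology $F\otimes\bigwedge^\bullet N_{jj'}^\vee$ it induces the filtration attached to $0\to N_j^\vee\to N_{jj'}^\vee\to N_{j'}^\vee\to0$. Hence $\kappa_{jj'}(m)$ and $\kappa_j\kappa_{j'}(m)$ differ by $\ch(m)$ times the Bott-Chern class of this sequence for $\ch\circ\lambda_{-1}$. That is exactly the correction for the change of metric on $T_{jj'}$.
\end{proof}

Write $i_X\colon X^\mu\to X$ for the inclusion. Thomason's concentration theorem \cite[Thm.~2.1]{Th2} says that, over $k$, the maps
\begin{equation}\label{eq:concentration}
i_{X*}\colon K_i(X^\mu)_\Lambda\longrightarrow K_i(X)_\Lambda
\end{equation}
are bijective. Its use in Arakelov geometry goes back to Tang \cite{Ta}.

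\begin{proposition}\label{prop:equivariant}
Each projective morphism $f\colon X\to Y$ of $\mu$-varieties over $\RR$ has a unique linear transfer such that $t_f\kappa_{i_X}=\kappa_{i_Y}t_{f^\mu}$. This family is transitive and satisfies {\rm(P), (B)} and {\rm(R)}.
\end{proposition}
\begin{proof}
The morphisms $i_X$ and $fi_X=i_Yf^\mu$ have transfers. By \eqref{eq:concentration} for $K_1$ and Lemma \ref{lem:formal}(1), $f$ has a weak transfer $t$. Let $\mu$ act on $X$ and $Y$ through $\mu_n$. On $\mu_n$-equivariant bundles, replace $t(m)$ by the mean of the elements $t(m\otimes\chi^\theta)\otimes\chi^{-\theta}$, $\theta\in\frac1n\ZZ/\ZZ$. This extends uniquely to a linear weak transfer on all equivariant bundles. By \eqref{eq:concentration} for $K_0$, there is a unique linear correction that yields the required identity. Transitivity follows from uniqueness. Lemma \ref{lem:formal}(2), with $p=i_X$, gives (D), (P) and (R).

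For (B), the same lemma reduces us to the immersions $i_X$ and to morphisms between varieties with trivial action. By Lemma \ref{lem:koszul} and uniqueness, $t_j=\kappa_j$ for every special $j$. A smooth base change of $i_X$ is special, so the first case follows.

In the second case, let $f'\colon X'\to Y'$ be the base change. It is transverse to $Y'^\mu$, whose inverse image is $X'^\mu$. Thus $i_{Y'}^*f'_*=f'^\mu_*i_{X'}^*$, and $t_{f'^\mu}$ defines a linear transfer for $f'$. By the last claim of Lemma \ref{lem:koszul} and (P), this transfer satisfies the identity that characterizes $t_{f'}$. Now (B) follows from (B) for $T^h$ and the smooth morphism $Y'^\mu\to Y$.
\end{proof}

\subsection{Elementary morphisms}
Let $D$ be a finite diagonalizable group of order $n$. If $\mu\times D$ acts on a variety or a complex, and $j\in\Hom(\mu,D)$, a subscript $(j)$ indicates the action of $\mu$ through $(\mathrm{id},j)$. Let $\ov\OO_{1/n}$ be the trivial line bundle with $\|1\|^2=1/n$.

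Suppose that $D$ acts trivially on $X$. Let $F$ be a $\mu\times D$-equivariant complex, and let $m_j\in M(F_{(j)})$ be given for all $j$. Choose an invariant metric, write $m_j=\ov F_{(j)}+\eta_j$ and put
\[
\av_D(m_j)=\Bigl(\ov F{}^D+\frac1n\sum_j\eta_j\Bigr)\otimes\ov\OO_{1/n}\in M(F^D).
\]
By orthogonality of characters, this is independent of the metric. By (P), it commutes with the transfers of morphisms on which $D$ acts trivially. The average for a product of groups is the iterated average.

\begin{lemma}\label{lem:torsor}
If $\pi\colon P\to X$ is a $\mu$-equivariant $D$-torsor over $\RR$, then $\av_D(t_{\pi_{(j)}}\pi^*m)=m$.
\end{lemma}
\begin{proof}
The map $\coprod_jP_{(j)}^\mu\to X^\mu$ is finite \'etale of degree $n$. By this and (P), we may take $m=\ov\OO$. Give $\pi_*\OO$ the $L^2$-metric, for which $\|1\|^2=n$. It suffices to show that the classes $T=T(\pi_{(j)},\ov\OO,\ov{\pi_*\OO})$ vanish. This can be checked after base change to all the $P_{(j')}$, where the torsor becomes trivial. By (B), we are reduced to $D_{(j)}\to\Spec\RR$.

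If $j$ is trivial, this morphism is over $\CC$ a sum of identity maps, so $T=0$. Otherwise there is a character $\lambda$ of $D$ with $\lambda\circ j=\chi^\theta\ne1$. The function $\lambda$ gives an isometry $\ov\OO\simeq\ov\OO\otimes\chi^\theta$ on $D_{(j)}$. Hence $T=e(\theta)T$, and $T=0$.
\end{proof}

An \emph{elementary morphism} is a proper morphism $p\colon[Z/D]\to\cY$, where $Z$ is a given variety with an action of $D$. For a chart $W$ of $\cY$, the variety $Z_W=Z\times_\cY W$ has an action of $\mu\times D$, and $h\colon Z_W\to W$ is projective. The pull-back of $p_*E$ to $W$ is $(h_*E)^D$. Moreover, $I[Z/D]=\coprod_j[Z_{(j)}^\mu/D]$, so that on $W^\mu$
\begin{equation}\label{eq:average}
Ip_*=\frac1n\sum_jIh_{(j)*}.
\end{equation}
Over $\RR$, each $(Z_W)_{(j)}$ is a chart of $[Z/D]$, to which we can pull back $m\in M(E)$. We define
\[
t_p(m)|_W=\av_D(t_{h_{(j)}}m).
\]
By Proposition \ref{prop:equivariant}, Lemma \ref{lem:descent} and \eqref{eq:average}, this is a transfer for $p$ that satisfies (P).

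\begin{proposition}\label{prop:elementary}
Let $p\colon[Z/D]\to\cY$ be elementary.
\begin{enumerate}
\item If $g\colon[Z'/D']\to[Z/D]$ is elementary, then $t_{pg}=t_pt_g$.
\item Property {\rm(B)} holds for every smooth $\cY'\to\cY$ such that $Z\times_\cY\cY'=[Z'/D']$, equivariantly for $D$, where $Z'$ is a variety with an action of $D'\times D$.
\item Property {\rm(R)} holds for $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
In (1), put $P=Z'\times_{[Z/D]}Z_W$. By equivariant transitivity, $t_pt_g(m)|_W$ is the average over $D\times D'$ of the transfers along $P\to W$. This morphism factors through the $D$-torsor $P\to Z'_W$. We average first over $D$ and apply Lemma \ref{lem:torsor}. What remains is $t_{pg}(m)|_W$. For (2), take a chart $W$ of $\cY'$ and argue in the same way with the $D'$-torsor $Z'\times_{\cY'}W\to Z\times_\cY W$.

For (3), work over $k$. Proposition \ref{prop:equivariant} gives
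\[
\chh(p_*E,t_pm)|_{W^\mu}=\chh(\ov\OO_{1/n})\cdot\frac1n\sum_jIh_{(j)*}\bigl(\chh(E,m)\Tdh(\ov h_{(j)})\bigr).
\]
There is a distinguished triangle $T_0\to T_h\to T_p$, where $T_0$ is the pull-back of the tangent complex of $\Spec k\to BD$. For $D=\prod\mu_{n_i}$, the complex $T_0$ has weight zero and is the sum of the complexes $[\OO\xrightarrow{n_i}\OO]$ in degrees $0$ and $1$. Hence
\[
\Tdh(T_0)^{-1}=1+\tfrac12(\dv n,0)=\chh(\ov\OO_{1/n}).
\]
Thus $\chh(\ov\OO_{1/n})\Tdh(\ov h_{(j)})$ is the pull-back of $\Tdh(\ov p)$, and \eqref{eq:average} concludes the proof.
\end{proof}

\subsection{Arbitrary proper morphisms}
We now show that elementary morphisms generate $K$-theory. Results of this kind underlie \cite{To,VV}.

\begin{lemma}\label{lem:unit}
Let $\cX$ be any arithmetic stack and $v\in K_0(\cX)_\Lambda$. If the degree zero part of $\ch(v)$ vanishes nowhere on $I\cX$, then $v$ is a unit.
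\end{lemma}
\begin{proof}
Let $\cX=[X/\GL_r]$ and let $G$ be the diagonal torus. By the projective bundle theorem and homotopy invariance \cite{Th1}, $K_0([X/G])$ is free of finite positive rank over $K_0(\cX)$. So we may replace $\cX$ by $[X/G]$. A residual gerbe is then banded by a finite subgroup $\Gamma\subset G$. Each character of $\Gamma$ extends to $G$ and is therefore realized by a line bundle. Hence the Grothendieck ring of the gerbe, tensored with $\Lambda$, is the ring of functions on $\Hom(\mu,\Gamma)$. In this ring $v$ is a unit. Noetherian induction and the localization sequence show that multiplication by $v$ is surjective on $G_0(\cZ)_\Lambda$ for every closed substack $\cZ$. Take $\cZ=\cX$.
\end{proof}

Let $\cX$ be tame and let $q\colon Z\to I\cX$ be a proper morphism from a variety. Choose $n$ such that $\sigma$ factors through $\mu_n$ on $Z$. By Lemma \ref{lem:finite}, $q$ defines an elementary morphism $p_q\colon Z\times B\mu_n\to\cX$. Put
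\[
u=\sum_{\theta\in\frac1n\ZZ/\ZZ}e(-\theta)\chi^\theta,\qquad
q_!F=p_{q*}(F\boxtimes u)\in K_0(\cX)_\Lambda .
\]
The direct image by $B\mu_{nn'}\to B\mu_n$ sends $u$ to $u$, so $q_!$ is independent of $n$. Since $\chi^\theta u=e(\theta)u$, the projection formula shows that the image of $q_!$ is an ideal.

Give the characters their canonical metrics. Then $\chh(\ov u)$ equals $n$ on the component of $IB\mu_n$ given by the projection $\mu\to\mu_n$, and is zero on the others. Thus Proposition \ref{prop:elementary}(3) reads
\begin{equation}\label{eq:star}
\chh\bigl(q_!F,t_{p_q}(\ov F\boxtimes\ov u)\bigr)=q_*\bigl(\chh(\ov F)\Tdh(\ov p_q)|_Z\bigr).
\end{equation}
In the ordinary Chow group of any chart this becomes
\begin{equation}\label{eq:geometric}
\ch(q_!F)\Td(T_{\cX/k})=q_*\tau_Z(F).
\end{equation}
If $q$ is an alteration, it follows from Lemma \ref{lem:unit} that $q_!1$ is a unit. Consequently, \emph{for an alteration $q$, the map $q_!$ is surjective, and $p_{q*}$ is surjective on every $K_i(\,\cdot\,)_\Lambda$.}

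\begin{theorem}\label{thm:existence}
There is a unique theory of generalized analytic torsion for orbifolds, denoted $t^h$, that extends the transfers of elementary morphisms.
\end{theorem}
\begin{proof}
Let $f\colon\cX\to\cY$ be a proper morphism of orbifolds. If $q$ is an alteration of $I\cX$, then $p_q$ and $fp_q$ have transfers and $p_{q*}$ is surjective on $K_1(\,\cdot\,)_\Lambda$. By Lemma \ref{lem:formal}(1), $f$ has a weak transfer $t'$. For every proper $q\colon Z\to I\cX$ put
\[
\phi_q(F)=(t_{fp_q}-t't_{p_q})(F\boxtimes u)\in\Dt(I\cY).
\]
By Proposition \ref{prop:elementary}(1), these maps are independent of $n$ and form a compatible family. If $q_!F=0$, then $\phi_q(F)=0$ by \eqref{eq:geometric} and Lemma \ref{lem:kernel}. Applying this to disjoint unions, we find a unique linear map $\phi$ on $K_0(\cX)_\Lambda$ with $\phi_q=\phi\circ q_!$ for all $q$. Hence $t_f=t'+\phi$ is the unique weak transfer such that
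\begin{equation}\label{eq:char}
t_ft_{p_q}=t_{fp_q}\quad\text{on all classes }F\boxtimes u.
\end{equation}
If $f$ is elementary, this is the previous transfer.

Let $p\colon\cZ\to\cX$ be elementary and let $q'$ be an alteration of $I\cZ$. Then $pp_{q'}=p_{Ip\circ q'}$. By \eqref{eq:char} and Proposition \ref{prop:elementary}(1), $t_ft_p$ and $t_{fp}$ agree on the image of $q'_!$, hence everywhere. It follows that $t_gt_ft_p=t_{gfp}=t_{gf}t_p$, which gives transitivity. Lemma \ref{lem:formal}(2) gives (D) and (P).

For a chart $W$ of $\cY$ we have $Z\times_\cY[W/\mu_n]=[Z_W/\mu_n]$. So Proposition \ref{prop:elementary}(2) applies to $p_q$ and $fp_q$, and Lemma \ref{lem:formal}(2) gives (B) for $[W/\mu_n]\to\cY$. The general case of (B) follows by Lemma \ref{lem:descent}, because a chart of a stack smooth over $\cY$ is a chart of $\cY$.
\end{proof}

\subsection{Classification}
A \emph{genus} is a family $S=(S_\theta)_{\theta\in\QQ/\ZZ}$ of power series with coefficients in $\RR\otimes_\QQ\Lambda$. We regard each $S_\theta$ as an additive class and put $S(E)=\sum_\theta S_\theta(E_\theta)$, viewed in $\Dt(IX)$. This class lies in the kernel $\mathcal H(IX)$ of $\dd$ and does not depend on metrics.

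\begin{theorem}\label{thm:classification}
For every genus $S$, the formula
\begin{equation}\label{eq:twist}
t^S_f(m)=t^h_f(m)-If_*\bigl(\ch(E)\Td(T_f)S(T_f)\bigr)
\end{equation}
defines a theory of generalized analytic torsion for orbifolds. Every theory equals $t^S$ for a unique genus $S$.
\end{theorem}
\begin{proof}
Transitivity of $t^S$ follows from (D) and the additivity of $S$. The other axioms are clear. Let $t$ be a theory. The differences $\Delta_f=t_f-t^S_f$ are homomorphisms $K_0(\cX)\to\mathcal H(I\cY)$. They satisfy (P), (B) and $\Delta_{gf}=\Delta_g\circ f_*+g_\flat\circ\Delta_f$. In particular $\Delta_{\mathrm{id}}=0$. For a morphism $X\to Y$ of $\mu$-varieties, we define $\Delta$ by passing to the quotient stacks and restricting to the chart $Y$.

\emph{Divisors.} Let $j\colon A\to X$ be a smooth invariant divisor and let $s$ be the canonical section of $L=\OO(A)$. The basic case is a pointwise fixed hyperplane in $\PP^{r+1}$ along which $L$ has weight $\theta$. The fixed component that contains it is a projective space. On that component, $\Delta_j(\OO)=Q_{\theta,r}(c_1(L))$ for a polynomial $Q_{\theta,r}$.

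In general, let $X'$ be the complement of the zero section in $(L\otimes\chi^{-\theta})^{\oplus(r+1)}$. The map $X'\to\PP^{r+1}$, $(x,v)\mapsto[s(x):v]$, is smooth and equivariant. The hyperplane and $A$ have the same inverse image in $X'$. Over a component $C$ of $X^\mu$ on which $L$ has weight $\theta$, the variety $X'$ is pointwise fixed. In any given degree, $\mathcal H(C)\to\mathcal H(X'|_C)$ is injective for large $r$. Indeed, $\mathcal H$ is analytic Deligne cohomology, a vector bundle has a section, and removing a subvariety of codimension $c$ does not change $H^i$ of a locally free or constant sheaf for $i\le c-2$ \cite{Sc}.

By (B), $\Delta_j(\OO)|_C=Q_{\theta,r}(c_1(L))$ in degrees small with respect to $r$. Applied to the hyperplanes themselves, this shows that the coefficients of $Q_{\theta,r}$ stabilize to a series $Q_\theta$. Applied to $A=\emptyset$, it gives $Q_0(0)=0$. Replacing the zero genus by $S$ subtracts $(1-e(-\theta)e^{-x})S_\theta(x)$ from $Q_\theta(x)$. So there is a unique $S$ for which all $Q_\theta$ vanish, and we fix it. Then $\Delta_j(j^*E)=0$ for every smooth divisor.

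\emph{Closed immersions.} The equality $\Delta_j(j^*E)=0$ also holds if $j$ is the zero locus of a transverse invariant section of a vector bundle. Indeed, pull-back to the flag bundle is injective on $\mathcal H$, and there $j$ is a composition of smooth divisors, each cut out by a section of a globally defined line bundle.

For an arbitrary closed immersion $j\colon A\to X$, let $\widetilde X$ be the blow-up of $X\times\PP^1$ along $A\times\infty$. Let $J\colon A\times\PP^1\to\widetilde X$ be the natural immersion and $i_0\colon X\to\widetilde X$ the fiber over $0$. Let $i_\infty\colon\PP(N\oplus\OO)\to\widetilde X$ be the exceptional divisor, with zero section $s$. For $F$ on $A$, the direct images of $F$ to $A\times\PP^1$ at $0$ and at $\infty$ have the same class. Hence $\Delta_{i_0j}(F)=\Delta_{i_\infty s}(F)$. Both $j_*F$ and $s_*F$ are restrictions of $J_*F$, and $s$ is a transverse zero locus with a retraction. The equality therefore reduces to $i_{0\flat}\Delta_j(F)=0$. Projecting to $X$ gives $\Delta_j=0$.

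\emph{Projective spaces.} As in \cite{BFL2}, we use the diagonal. Let $\pi\colon P\to\Spec\RR$ be the projective space of a representation of $\mu$, and let $R$ be its tautological quotient bundle. The diagonal followed by a projection is the identity, so its Koszul resolution gives
\[
\sum_i(-1)^i\Delta_\pi(\OO(-i))\ch({\textstyle\bigwedge^i}R^\vee)=0.
\]
The $\OO(-i)$ and the $\bigwedge^iR^\vee$, $0\le i\le\dim P$, are two bases of $K_0(P)_\Lambda$. By \eqref{eq:concentration}, the classes $\ch(\bigwedge^iR^\vee)$ are independent in the cohomology of $P^\mu$. Hence $\Delta_\pi=0$. By (B), (P) and factorization, $\Delta$ vanishes for all projective morphisms of $\mu$-varieties.

\emph{Orbifolds.} Factor $p_q\colon Z\times B\mu_n\to\cX$ through its graph $\widetilde p\colon Z\times B\mu_n\to\cX\times B\mu_n$. Over each chart, $\widetilde p$ is a projective morphism of $\mu$-varieties. So $\Delta_{\widetilde p}=0$. This applies in particular to the diagonal of $B\mu_n$, which sends $\OO$ to $\bigoplus\chi^\theta\boxtimes\chi^{-\theta}$. For $\pi\colon B\mu_n\to\Spec\RR$ we get $\sum_\theta\Delta_\pi(\chi^\theta)\ch(\chi^{-\theta})=0$ on $IB\mu_n$, whence $\Delta_\pi=0$. By (B) and (P), $\Delta_{p_q}=0$ for all $q$. Finally $\Delta_f\circ p_{q*}=\Delta_{fp_q}=0$, and so $\Delta_f=0$.
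\end{proof}

\section{Arithmetic Grothendieck-Riemann-Roch}\label{sec:ARR}

In this section $f\colon\cX\to\cY$ is a proper morphism of arithmetic stacks over $\ZZ$.

\subsection{Statement and reductions}

\paragraph{Admissible complexes.}
We first specify the complexes to which the theorem applies.

\begin{definition}
A perfect complex $E$ on $\cX$ is \emph{$f$-admissible} if there is an integer $r$ such that $R^if_*(E\otimes\mathcal M)=0$ for all $i>r$ and all quasi-coherent sheaves $\mathcal M$.
\end{definition}

Then $f_*E$ is bounded and has coherent cohomology \cite{Ol}, so it is perfect. Thus $\ov f_*(E,m)=(f_*E,t_fm)$ is defined. The admissible complexes form a triangulated subcategory, stable under tensor product with perfect complexes. Since $\cY$ has affine diagonal, the condition can be tested over affine schemes and is stable under flat base change. If $f$ is tame, every perfect complex is admissible.

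If $\cY$ is tame, the condition says that $H^i(\cX,E\otimes\mathcal M)$ vanishes for large $i$, uniformly in $\mathcal M$. It is then independent of $f$, and is preserved by representable pull-back, by the projection formula. These complexes are the compact objects studied in \cite{HR}. On a quotient by a finite group, they include the perfect complexes over the skew group algebra.

\medskip
\paragraph{The direct image of the Chern character.}
Assume that $\cY$ is tame, and let $\ov E$ be admissible. Although $If$ need not be proper, we now give a meaning to $If_*(\chh(\ov E)\,y)$.

Let $q\colon Z^\circ\to I\cX$ be a proper morphism from a connected variety, so that $\sigma$ embeds some $\mu_n$ in the automorphism group. A \emph{model} of $q$ consists of a variety $Z$ that contains $Z^\circ$ as a dense open subscheme, a proper morphism $x\colon Z\to\cX$ that extends the given one, and a finite flat subgroup $H\subset\Aut(x)$ that extends $\mu_n$.

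The morphisms whose components admit models form a large class. Indeed, let $C$ be an integral scheme proper over $I\cX$. After a finite cover, $C\to\cX$ factors through a scheme finite over $\cX$, and over that scheme we take a Nagata compactification. Passing to the closure in the Hilbert scheme of the automorphism group makes the closure of $\mu_n$ flat. An alteration of the result is a model.

Fix a model. The Cartier dual $H^\vee$ is finite over the normal scheme $Z$. Hence the characters $\chi^\theta$, $\theta\in\frac1n\ZZ/\ZZ$, extend to $H$. The locus where $\chi^{1/n}\colon H\to\mu_n$ is an isomorphism maps to $I\cX$. It contains $Z^\circ$, which is dense and proper over $I\cX$, and so it equals $Z^\circ$. It follows that \emph{at each point of $Z\setminus Z^\circ$ the character $\chi^{1/\ell}$ is trivial for some prime $\ell\mid n$.} In characteristic zero $H^\vee$ is \'etale, so $Z_\RR=Z^\circ_\RR$.

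Let $\cZ=B_ZH$. It is an arithmetic stack, with a projection $\pi\colon\cZ\to Z$ and a proper representable morphism $p\colon\cZ\to\cX$. For an admissible metrized complex $\ov P$ on $\cZ$, the complexes $P^\theta=\pi_*(P\otimes\chi^{-\theta})$ are perfect. Over $Z^\circ$ they are the weight components of $P$, so they inherit metrics. Put
\[
c(\ov P)=\sum_{\theta\in\frac1n\ZZ/\ZZ}e(\theta)\chh(\ov P{}^\theta)\in\cha(Z)_\sm .
\]
This class is additive in distinguished triangles up to their Bott-Chern classes. For a metrized complex $\ov F$ on $Z$ we have
\begin{equation}\label{eq:ctwist}
c(\ov P\otimes\chi^\theta\otimes\pi^*\ov F)=e(\theta)\,c(\ov P)\chh(\ov F).
\end{equation}

\begin{lemma}\label{lem:boundary}
\begin{enumerate}
\item The class $c(\ov P)$ annihilates the kernel of the surjection $\cha(Z)\to\cha(Z^\circ)$.
\item If $\ov V$ is a hermitian vector bundle on $\cZ$, then $c(\ov P\otimes\ov V)=c(\ov P)\,y$ for any $y\in\cha(Z)$ that extends the class $\sum e(\theta)\chh(\ov V_\theta)$ on $Z^\circ$.
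\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be a perfect complex on $\cZ$ that is acyclic over $Z^\circ$. We claim that $c(P\otimes C)=0$. By d\'evissage we may assume that $C$ is a sheaf over an integral closed subscheme of $Z\setminus Z^\circ$. Some $\chi^{1/\ell}$ is trivial on that subscheme, so $C\otimes\chi^{1/\ell}\simeq C$. By \eqref{eq:ctwist}, $c(P\otimes C)=e(1/\ell)\,c(P\otimes C)$, which proves the claim.

The kernel in (1) is spanned by the cycles supported on $Z\setminus Z^\circ$. Apply Lemma \ref{lem:vertical} to alterations of these cycles. It shows that the kernel is spanned by the classes $\chh(F)$ with $F$ acyclic over $Z^\circ$. Now (1) follows from \eqref{eq:ctwist} and the claim for $C=\pi^*F$.

For (2), let $F_\theta$ be the coherent sheaf $R^0\pi_*(V\otimes\chi^{-\theta})$. The cone of $\bigoplus\pi^*F_\theta\otimes\chi^\theta\to V$ is acyclic over $Z^\circ$. The claim and \eqref{eq:ctwist} give the formula with $y=\sum e(\theta)\chh(\ov F_\theta)$. By (1), any other extension gives the same product.
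\end{proof}

Since $I\cY\to\cY$ is finite and $Z$ is normal, $If\circ q$ extends to a proper morphism $g\colon Z\to I\cY$. For $y\in\cha(Z^\circ)$, choose an extension $\widetilde y$ to $Z$ and put
\[
\phi_q(y)=g_*\bigl(c(p^*\ov E)\,\widetilde y\bigr)\in\cha(I\cY).
\]
By Lemma \ref{lem:boundary}(1), the choice is irrelevant. Clearly $\phi_q(\am(\eta))=\am(If_*(\ch(\ov E)\,q_*\eta))$.

The formation of $P^\theta$ commutes with base change between varieties, because $\pi$ is flat and such base changes have finite Tor-dimension. By the projection formula, the $\phi_q$ are compatible with morphisms of models. For an arbitrary morphism $Z'^\circ\to Z^\circ$ over $I\cX$, an alteration of the closure of its graph in $Z'\times_\cX Z$ is a model $Z''$ that maps to both $Z'$ and $Z$. Every class on $Z'^\circ$ is a direct image from $Z''^\circ$, up to the image of $\am$. Therefore the $\phi_q$ are independent of the models and form a compatible family.

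Proposition \ref{prop:codescent} now gives a linear map
\[
\langle\ov E,\,\cdot\,\rangle\colon\cha(I\cX)\longrightarrow\cha(I\cY),\qquad\langle\ov E,q_*y\rangle=\phi_q(y).
\]
By uniqueness and Lemma \ref{lem:boundary}(2), for every metrized perfect complex $\ov V$ on $\cX$,
\begin{equation}\label{eq:module}
\langle\ov E\otimes\ov V,y\rangle=\langle\ov E,\chh(\ov V)\,y\rangle .
\end{equation}

\begin{definition}\label{def:rhs}
For $\alpha=(E,\ov E+\eta)$ with $E$ admissible, we put
\[
If_*\bigl(\chh(\alpha)\Tdh(\ov f)\bigr)=\langle\ov E,\Tdh(\ov f)\rangle+\am(\ov f_\flat\eta).
\]
If $\cY$ is not tame, this symbol denotes the family of classes on the schemes $W^\mu$ obtained by applying the definition to each $f_W$.
\end{definition}

This depends only on $\alpha$ and is additive. If $f$ is tame, every model has $Z=Z^\circ$, and we recover the direct image of section \ref{sec:chow}. If neither $f$ nor $\cY$ is tame, it is part of the next theorem that the family comes from an element of $\cha(I\cY)$. That element is unique by Lemma \ref{lem:descent}.

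\medskip
\paragraph{Statement.}
We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\ov f\colon\cX\to\cY$ be a proper morphism of arithmetic stacks over $\ZZ$, with a metric on its tangent complex. Let $\ov f_*$ be the direct image attached to a theory of generalized analytic torsion for orbifolds, and let $S$ be the genus of that theory. For every $\alpha=(E,m)$ with $E$ $f$-admissible, the equality
\[
\chh(\ov f_*\alpha)=If_*\bigl(\chh(\alpha)\Tdh(\ov f)\bigr)-\am\bigl(If_*(\ch(E)\Td(T_f)S(T_f))\bigr)
\]
holds in $\cha(I\cY)$. If $f$ is tame, in particular if it is representable, the equality holds for every $\alpha\in\widehat K_0(\cX)$.
\end{theorem}

For flat varieties we have $I\cX=\cX$, only $S_0$ intervenes, and this is \cite[Thm.~6.3]{BFL3} over $\ZZ$. Nothing is lost by ignoring wave front sets, because the Chow groups with a fixed wave front set inject into those with arbitrary currents \cite[\S2]{BFL3}. For schemes with an action of $\mu_n$, arithmetic fixed point formulas with the spectral torsion are due to K\"ohler and R\"ossler \cite{KR} and, for generically smooth morphisms, to Tang \cite{Ta}. Proposition \ref{prop:equivariant} is their counterpart for arbitrary projective morphisms. Ma proved the anomaly, immersion and submersion formulas for Quillen metrics on orbifolds \cite{Ma1,Ma2}. Freixas i Montplet and von Pippich obtained a Riemann-Roch isometry for hyperbolic orbifold curves \cite{FP}. Chinburg, Pappas and Taylor studied equivariant Arakelov-Euler characteristics of tame actions of finite groups \cite{CPT}.

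Theorem \ref{thm:main} goes beyond these results in three respects. First, it holds in all degrees for morphisms of stacks that need not be representable, projective or generically smooth. Second, it is exact at every prime, with stabilizers that may be wild or non-reduced. Third, by Theorem \ref{thm:classification}, it covers every theory of generalized analytic torsion for orbifolds.

\medskip
\paragraph{Reductions.}
By \eqref{eq:twist}, it suffices to treat the theory $t^h$, for which $S=0$. We use this theory from now on.

\begin{lemma}\label{lem:tame}
Theorem \ref{thm:main} holds if $f$ is tame.
\end{lemma}
\begin{proof}
We must show that $\delta_f(E)=0$. By (D), this class has zero curvature. By (B) and base change for $If_*$, its pull-back to $I[W/\mu_n]$ is $\delta_{f_W}(E)$. In view of Lemma \ref{lem:descent}, we may replace $f$ by $f_W$ and so assume that $\cX$ is tame. Let $q$ be an alteration of $I\cX$. Then $p_{q*}$ is surjective on $K_0(\,\cdot\,)_\Lambda$, and $p_q$ and $fp_q$ satisfy (R) by Proposition \ref{prop:elementary}(3). We conclude by Lemma \ref{lem:formal}(2).
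\end{proof}

\medskip
\paragraph{The wild case.}
The last step applies Lemma \ref{lem:tame} to the representable morphisms $p\colon B_ZH\to\cX$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (B) and Definition \ref{def:rhs}, we may assume that $\cY$ is tame. The difference $\delta(E)$ between the two sides is independent of $m$. It defines a linear map on the Grothendieck group of admissible complexes tensored with $\Lambda$, which is a module over $K_0(\cX)_\Lambda$. So it suffices to find a unit $v\in K_0(\cX)_\Lambda$ with $\delta(E\cdot v)=0$ for all admissible $E$.

Choose an alteration $q\colon Z^\circ\to I\cX$ with a model $(Z,H)$. We keep the previous notation, the integer $n$ depending on the component. The character $\chi^{1/n}$ defines a morphism $\pi'\colon\cZ\to Z\times B\mu_n$, which is an isomorphism over $Z^\circ$. We have $fp=p_g\pi'$, because the two corresponding homomorphisms from the flat group $H$ agree over $Z^\circ$. Pull $u$ back to $\cZ$ and put
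\[
v=p_*u,\qquad m_v=t_p(\ov u),\qquad y=\Tdh(\ov p_g)|_{Z^\circ},
\]
where $p_g$ carries the metric of $\ov f\,\ov p$.

The class $\chh(\ov u)$ vanishes on a component of $I\cZ$ unless the composition $\mu\to H\to\mu_n$ is the projection. In that case $H\to\mu_n$ is surjective, hence an isomorphism. So $\chh(\ov u)$ equals $n$ on a copy of $Z^\circ\times B\mu_n$, and is zero on the rest of $I\cZ$. Lemma \ref{lem:tame} for $p$ gives
\begin{equation}\label{eq:v}
\chh(v,m_v)\Tdh(\ov f)=Ip_*\bigl(\chh(\ov u)\Tdh(\ov f\,\ov p)\bigr)=q_*y .
\end{equation}
The degree zero part of $q_*y$ vanishes nowhere. By Lemma \ref{lem:unit}, $v$ is a unit.

Let $\ov E$ be admissible, and put $\ov P=p^*\ov E$ and $\alpha=(E\cdot v,\ov E\otimes m_v)$. By \eqref{eq:module} and \eqref{eq:v},
\begin{align*}
If_*\bigl(\chh(\alpha)\Tdh(\ov f)\bigr)&=\langle\ov E,\chh(v,m_v)\Tdh(\ov f)\rangle\\
&=\langle\ov E,q_*y\rangle=g_*\bigl(c(\ov P)\Tdh(\ov p_g)|_Z\bigr).
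\end{align*}
On the other hand, by (P) and transitivity, $\ov f_*\alpha$ is the direct image of $\ov P\otimes\ov u$ by $fp=p_g\pi'$. We have $\pi'_*P=\bigoplus P^\theta\boxtimes\chi^\theta$, and $\pi'$ is an isomorphism over $\RR$. Hence
\[
\pi'_*(\ov P\otimes\ov u)=\Bigl(\sum_\theta e(\theta)\ov P{}^\theta\Bigr)\boxtimes\ov u .
\]
Formula \eqref{eq:star} for $g$ now gives $\chh(\ov f_*\alpha)=g_*(c(\ov P)\Tdh(\ov p_g)|_Z)$. Thus $\delta(E\cdot v)=0$.
\end{proof}

\subsection{Limits of the theorem and examples}
One might hope to regularize the unbounded complexes $f_*E$, and so obtain a formula on the whole of $\widehat K_0(\cX)$ for every proper $f$. This is impossible, for instance for the moduli stack of stable curves of genus at least two.

\begin{proposition}\label{prop:nogo}
Let $f\colon\cX\to\Spec\ZZ$ be a proper Deligne-Mumford arithmetic stack. Let $\ell$ be a prime that divides the order of the stabilizer of a complex point. Then there is $\eta\in\Dt(I\cX)$ such that $(0,\eta)$ vanishes in $\widehat K_0(\cX)$, while $\ov f_\flat\eta$ is a nonzero rational multiple of $\log\ell$. In particular, no homomorphism $\widehat K_0(\cX)\to\cha(\Spec\ZZ)$ sends $(0,\eta)$ to $\am(\ov f_\flat\eta)$ for all $\eta$.
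\end{proposition}
\begin{proof}
Choose a point over a number field $K$ with an automorphism of order $\ell$. After enlarging $K$, it contains a primitive $\ell$-th root of unity $\zeta$, and the point extends to $\OO_K$ by properness. The diagonal of $\cX$ is finite and unramified, so the automorphism extends and has order $\ell$ everywhere. We get a proper representable morphism $b\colon\cZ=\Spec\OO_K\times B(\ZZ/\ell)\to\cX$.

Let $L$ be the character defined by $\zeta$, and put $\lambda=1-\zeta$. The complexes $[\OO\xrightarrow{\lambda}\OO]$ and $[L\xrightarrow{\lambda}L]$ resolve the same sheaf $\OO/\lambda$. Each of them trivializes this sheaf in $V(\cZ)$. The two trivializations differ by an element $x\in K_1(\cZ)$, whose restriction to the generic fiber is $\pm\{\lambda\}\cdot(1-[L])$ up to torsion. Put $\eta=\reg(b_*x)$. Then $(0,\eta)$ is isomorphic to $(0,0)$. Over $\RR$, the direct image by $fb$ consists in taking invariants and then the norm. Theorem \ref{thm:existence} and Lemma \ref{lem:formal}(1) give
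\[
\ov f_\flat\eta=\reg((fb)_*x_\RR)=\pm\log|N_{K/\QQ}\lambda|=\pm\frac{[K:\QQ]}{\ell-1}\log\ell .\qedhere
\]
\end{proof}

We end with two computations, which display the contributions of the twisted components of the inertia.

\begin{example}
Let $\cX$ be the $n$-th root stack of $\Spec\ZZ$ at a prime $\ell$, which may divide $n$, and let $A$ be its tautological divisor. Then $f\colon\cX\to\Spec\ZZ$ is tame and is an isomorphism over $\RR$. With trivial metrics, $\Tdh(\ov f)=\Tdh(\OO(A))\Tdh(\OO(nA))^{-1}$. The inertia consists of $\cX$ and $n-1$ vertical copies of $B\mu_n$. For $E=\OO(rA)$ with $0\le r<n$, the arithmetic degree of the right side of the formula is
\[
\Bigl(\frac rn-\frac{n-1}{2n}+\frac1n\sum_{\zeta^n=1,\ \zeta\ne1}\frac{\zeta^r}{1-\zeta^{-1}}\Bigr)\log\ell .
\]
The sum, which comes from the vertical components, equals $(n-1)/2-r$. So the total is zero, in agreement with $f_*E=\OO$.
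\end{example}

\begin{example}
Let $G=\{1,\gamma\}$ and $\cX=BG$, which is wild at $2$. Its inertia consists of $BG$ and of $BG$ over $\ZZ[1/2]$. The regular representation $E=\ZZ[G]$ is admissible. Give it the invariant metric with $\|1\pm\gamma\|^2=4a_\pm$. The direct image is $\ZZ(1+\gamma)\otimes\ov\OO_{1/2}$, of degree $-\frac12\log(2a_+)$. On the right side, the first component contributes $-\frac14\log(4a_+a_-)$. The second has the model $(\Spec\ZZ,G)$ and contributes $-\frac14\log(a_+/a_-)$. The sum is again $-\frac12\log(2a_+)$. Thus the term in $\log2$ is determined, although the second component has no fiber at $2$.
\end{example}

\end{document}
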